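\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\recall}[1]{\par\smallskip\noindent\emph{Recall.} #1\par\smallskip}
\newcommand{\upshot}[1]{\par\smallskip\noindent\textbf{Upshot.} #1\par\smallskip}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Rr}{\mathcal R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}

\title[Linnik's conjecture for polynomials]{Solutions of $x_1^2+x_2^2-x_3^2=D$ with very small $x_3$:\\ Linnik's conjecture for polynomials over large finite fields}
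\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $q$ be a power of an odd prime $p$, and let $D\in\F_q[t]$ be square-free of even degree $N$. We count the solutions of $x_1^2+x_2^2-x_3^2=D$ with $\deg x_1,\deg x_2\le N/2$ and $\deg x_3<m$. For every such $D$ and every $m\le N/2$ we obtain the expected main term, with relative error at most $70^Nq^{1-(1/2-1/p)m}$. In large characteristic this is close to square-root cancellation.

It follows that, for every $\varepsilon>0$ and every fixed odd $q\ge q_0(\varepsilon)$, all such $D$ of large degree have a solution with $|x_3|<|D|^\varepsilon$. The same holds for $x_1^2+x_2^2+x_3^2=D$. This proves the function field form of Linnik's conjecture on two squares and a microsquare, for $q$ large in terms of $\varepsilon$. Over the integers, the spectral method gives the exponent $4/9$, and it stops at $1/3$ even under the Lindel\"of hypothesis. Our proof uses no automorphic forms. It shows that the large Frobenius eigenvalues in the count vary smoothly with $D$, and then removes them by a mean square estimate.
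\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Linnik \cite[Ch.~XI]{Li} conjectured that every large odd square-free integer $D\not\equiv7\bmod8$ can be written as $x_1^2+x_2^2+x_3^2$ with $|x_3|\le D^\varepsilon$. Friedlander and Iwaniec \cite{FI} and Baier \cite{Ba} ask how small $x_3$ can be made in the equation $x_1^2+x_2^2-x_3^2=D$. Both problems require a sum of two squares in a very thin set, and this for \emph{every} admissible $D$.

We study these problems in $\F_q[t]$, where $q$ is a power of an odd prime $p$. Put $|f|=q^{\deg f}$. Fix $\eta\in\F_q^\times$, and let $\sigma=1$ if $\eta$ is a square and $\sigma=-1$ otherwise. For $D$ of degree $N=2n$ and $1\le m\le n$, let
\[
\Rr(D;m)=\#\{x\in\F_q[t]^3:\ x_1^2-\eta x_2^2-x_3^2=D,\ \ \deg x_1,\deg x_2\le n,\ \ \deg x_3<m\}.
\]
The equation of the title is the case $\eta=-1$. The square classes of $\eta$ and of the leading coefficient of $D$ take the place of signs, so the analogues of the sphere and of both hyperboloids are included.

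If $\sigma=-1$, then $x_1^2-\eta x_2^2$ is a norm from $\F_{q^2}[t]$. In this case the bounds on $x_1,x_2$ are automatic, and it is necessary that $N$ be even. If $\sigma=1$, these bounds exclude trivial solutions.

\subsection{Previous work and related problems}
\emph{The integers.} For square-free $D\equiv5\bmod 8$, Friedlander and Iwaniec \cite{FI} counted the solutions of $x_1^2+x_2^2-x_3^2=D$ with $x_3$ of size $M\ge D^{1/2-1/1332}$. Baier \cite{Ba} extended the range to $M\ge D^{4/9+\varepsilon}$ by counting closed geodesics near the point $i$, and he also treated non-fundamental and square discriminants. On the sphere, the exponent $4/9$ is due to Humphries and Radziwi\l\l\ \cite{HR}. The generalised Lindel\"of hypothesis lowers it to $1/3$ in both cases. To go further along these lines one would need cancellation between different automorphic forms. For almost all $D$, Linnik's conjecture was proved by Wooley \cite{Wo}, and Sun and Zhao \cite{SZ} recently found the optimal size of $x_3$.

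\medskip
\emph{Function fields.} Here the Riemann hypothesis is a theorem. Altu\u{g} and Tsimerman \cite{AT} used it to prove the metaplectic Ramanujan conjecture, with applications to ternary forms. Input of this strength is what gives the exponent $1/3$ over the integers. We know of no earlier result below that exponent which holds for every square-free $D$.

\medskip
\emph{Geometric methods.} Shende and Tsimerman \cite{ST} studied equidistribution problems of Linnik's type by \'etale cohomology. The work closest to ours in method is Sawin's \cite{Sa} on divisor functions in short intervals. He compares a special interval with a generic one by vanishing cycles, and obtains square-root cancellation up to a loss of order $1/p$ in the exponent. Sawin and Shusterman \cite{SS} count the prime values of $z^2+D$ when $D$ is fixed and $\deg z\to\infty$; see also \cite{GWX} for recent work on Landau's problems. Our regime is the opposite one, since $z$ is tiny compared with $D$.

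\subsection{Main results}
For square-free $E\in\F_q[t]$ let $\chi_E(u)=\big(\frac Eu\big)$ be the Jacobi symbol, and let $L(s,\chi_E)=\sum_u\chi_E(u)|u|^{-s}$, where $u$ runs over the monic polynomials.

\begin{theorem}[Asymptotic formula]\label{thm:main}
Let $q$ be a power of an odd prime $p$. Let $D\in\F_q[t]$ be square-free of degree $N=2n$, and let $1\le m\le n$. Then
\[
\left|\frac{\Rr(D;m)}{q-\sigma}-\Big(1-\frac1q\Big)L(1,\chi_{-\eta D})\,q^m\right|\le 2N\,6^{N+m}\,q^{(\frac12+\frac1p)m+1}.
\]
\end{theorem}

For $\eta=-1$ the main term is a multiple of $L(1,\chi_D)$ times the number of choices for $x_3$, as in \cite[Theorem~1]{Ba}. The factor $2N\,6^{N+m}$ is $|D|^{O(1/\log q)}$, so it is harmless once $q$ is large.

\begin{corollary}[Linnik's conjecture]\label{cor:linnik}
Let $0<\varepsilon\le1/2$, and let $q\ge70^{12/\varepsilon}$ be an odd prime power. Let $D\in\F_q[t]$ be square-free of even degree $N>12/\varepsilon$.
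\begin{enumerate}[label=(\roman*)]
\item For $\varepsilon N\le m\le N/2$, the formula of Theorem~\ref{thm:main} has relative error at most $q^{1-m/12}$.
\item Each of the equations
\[
x_1^2+x_2^2-x_3^2=D,\qquad x_1^2+x_2^2+x_3^2=D
\]
has a solution with $|x_1|,|x_2|\le|D|^{1/2}$ and $|x_3|<|D|^\varepsilon$.
\end{enumerate}
\end{corollary}

Here $q$ stays fixed while $N\to\infty$, and every odd characteristic is allowed. Two limitations should be stated. The field has to be large in terms of $\varepsilon$, and the method gives nothing over the integers.

Both results come from a theorem on divisors. Let $V_m$ be the space of polynomials of degree less than $m$, and let $\tau_j(f)$ be the number of monic divisors of $f$ of degree $j$. Put
\[
S_j(D)=S_j(D;m)=\sum_{z\in V_m}\tau_j(D+z^2).
\]
For $j\le m$ this sum is elementary, because $z$ runs through complete residue systems. The theorem says that nothing changes beyond that range.

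\begin{theorem}[Divisors of any size]\label{thm:div}
Let $D\in\F_q[t]$ be square-free of degree $N$, and let $1\le m\le j\le N/2$. Then
\[
|S_j(D)-S_m(D)|\le6^{N+m}\,q^{(\frac12+\frac1p)m+1}.
\]
\end{theorem}

\subsection{The strategy in brief}
\emph{Step 1: divisors.} The count $\Rr(D;m)$ is a linear combination of the $S_j(D)$. The sums with $j\le m$ give the main term.

\emph{Step 2: a typical $D$.} On average over $D$, the difference $S_j(D)-S_m(D)$ has size at most about $q^{m/2}$. This is a short computation with Ramanujan sums.

\emph{Step 3: varying $D$.} The sum $S_j(D)$ counts the points of an $m$-dimensional variety $uv=D+z^2$. We show that its cohomology in degrees above $m+2m/p+2$ forms a local system on the space of \emph{all} square-free $D$. The difficulty lies at infinity. There the equation becomes $uv=z^2$, and the compactified variety is singular along sets of large dimension. We prove that, outside a small set, these singularities do not change when $D$ moves.

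\emph{Step 4: every $D$.} The sizes of the Frobenius eigenvalues of such a local system are the same at all points. By Step~2 the large eigenvalues cancel for a typical $D$. Hence they cancel for every square-free $D$. A bound for Betti numbers controls the remaining ones.

\subsection{What is new}
The use of vanishing cycles follows Sawin \cite{Sa}. Bounding Frobenius eigenvalues through a mean square is a well-known device; see Hooley \cite{Ho}. The new part is Step~3. The singular locus at infinity is too large to be discarded, as it is in \cite{Sa}. We trivialise the family along it instead (Lemma~\ref{lem:triv}), by a form of the versality argument of singularity theory. We then bound the set where this fails, using the differential $d\log(z^2/D)$ (Lemma~\ref{lem:bad}).

\subsection{Plan of the paper}
Section~\ref{sec:prelim} states the results which we quote. Section~\ref{sec:div} contains Steps~1 and~2, and Section~\ref{sec:geom} contains Step~3. The proofs are completed in Section~\ref{sec:proofs}, and Section~\ref{sec:open} lists open problems.

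\section{Preliminaries}\label{sec:prelim}
We label quoted results as Facts. Fix a prime $\ell\ne p$ and an embedding $\Ql\to\mathbb C$. All sheaves are constructible $\Ql$-sheaves, and \emph{lisse} is the usual word for a local system.

\subsection{Quadratic \texorpdfstring{$L$}{L}-functions}

\begin{fact}[Weil; see \cite{Ro}]\label{F:weil}
Let $E$ be square-free of degree $N\ge1$. Then $\mathcal L(X,\chi_E)=\sum_{u\text{ monic}}\chi_E(u)X^{\deg u}$ is a polynomial of degree at most $N-1$, and its inverse roots have absolute value at most $\sqrt q$.
\end{fact}

\subsection{Point counts and weights}

\begin{fact}[Grothendieck, Deligne; {\cite[3.3.1, 3.4.1]{De3}}]\label{F:deligne}
Let $U$ be a smooth, geometrically connected variety of dimension $d$ over $\F_q$, and let $\pi:Z\to U$ be separated and of finite type.
\begin{enumerate}[label=(\alph*)]
\item The stalk of $R^i\pi_!\Ql$ at $D\in U(\F_{q^r})$ is the $i$-th compactly supported cohomology group of the geometric fibre, and
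\[
\#Z_D(\F_{q^r})=\sum_i(-1)^i\tr(\Frob_D\mid R^i\pi_!\Ql).
\]
\item The sheaf $R^i\pi_!\Ql$ is mixed of weights at most $i$. In particular, the eigenvalues of $\Frob_D$ on it have absolute value at most $q^{ri/2}$. If it is lisse, each of its irreducible constituents is pure of some integer weight $k$; that is, its eigenvalues have absolute value $q^{rk/2}$ for all $r$ and all $D\in U(\F_{q^r})$.
\item Let $\mathcal H$ be lisse and pure of weight $0$, and let $\mathcal H_0$ be its coinvariants under the geometric fundamental group. Then the eigenvalues of $\Frob_q$ on $\mathcal H_0$ have absolute value $1$, and
\[
q^{-rd}\sum_{D\in U(\F_{q^r})}\tr(\Frob_D\mid\mathcal H)=\tr(\Frob_q^r\mid\mathcal H_0)+O_{\mathcal H}(q^{-r/2}).
\]
\end{enumerate}
\end{fact}

\begin{fact}[Wan--Zhang; {\cite[\S1.2]{WZ}}]\label{F:betti}
Over an algebraically closed field, let $Z\subset\A^a$ be defined by $b$ equations of degree at most $d$, and assume $\dim Z=a-b$. Then
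\[
\sum_i\dim H^i_c(Z,\Ql)\le\binom{a-1}{b-1}(d+1)^a.
\]
\end{fact}

\subsection{Vanishing cycles}
Throughout, $K$ denotes an algebraically closed field of characteristic $p$, and $R=K[[\varpi]]$. Let $T$ be of finite type over $R$, with special fibre $T_0$ and geometric generic fibre $T_1$. A sheaf $\mathcal F$ on $T$ has a complex of vanishing cycles $\Phi(\mathcal F)$ on $T_0$, which measures the change in cohomology between the two fibres.

\begin{fact}\label{F:vc}
\begin{enumerate}[label=(\alph*)]
\item If $T$ is proper over $R$, there is a long exact sequence \cite{De1}
\[
H^{i-1}(T_0,\Phi(\mathcal F))\to H^i(T_0,\mathcal F)\to H^i(T_1,\mathcal F)\to H^i(T_0,\Phi(\mathcal F)).
\]
\item The formation of $\Phi(\mathcal F)$ commutes with smooth pullback. It vanishes where $T$ is smooth over $R$ and $\mathcal F$ is constant \cite{De1}. It also vanishes if $(T,\mathcal F)$ is obtained by base change from $K$ \cite[Cor.~2.16]{De2}.
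\item If both fibres have dimension at most $m$, the support of $\mathcal H^a\Phi(\mathcal F)$ has dimension at most $m-a$ \cite[4.4.2]{BBD}.
\item A sheaf on a smooth variety $U$ is lisse if, for every $R$ as above and every map $\Spec R\to U$, the specialisation map between its two stalks is bijective \cite[IX, \S2]{SGA4}.
\end{enumerate}
\end{fact}

\begin{fact}[Artin; {\cite[Cor.~2.6]{Ar}}]\label{F:artin}
Let $T$ and $T'$ be of finite type over $\A^1_R$, with $K$-points $y$ and $y'$ in their special fibres. If the complete local rings at $y$ and $y'$ are isomorphic over $\A^1_R$, then $(T,y)$ and $(T',y')$ have a common \'etale neighbourhood over $\A^1_R$.
\end{fact}

\section{From solutions to divisors}\label{sec:div}
This section is elementary. We write $z$ for $x_3$.

\subsection{The count in terms of divisors}

\begin{lemma}\label{lem:red}
If $\deg D=2n$ and $1\le m\le n$, then
\[
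\frac{\Rr(D;m)}{q-\sigma}=\begin{cases}S_n(D),&\sigma=1,\\[2pt] 2\sum_{j<n}(-1)^jS_j(D)+(-1)^nS_n(D),&\sigma=-1.\end{cases}
\]
\end{lemma}

\begin{proof}
Fix $z\in V_m$. The polynomial $f=D+z^2$ has degree $2n$.

\emph{The case $\sigma=1$.} A linear substitution turns the equation into $uv=f$ with $\deg u,\deg v\le n$. This has $(q-1)\tau_n(f)$ solutions.

\emph{The case $\sigma=-1$.} We count the elements of $\F_{q^2}[t]$ with norm $f$. There are $q+1$ choices for the leading coefficient. A prime of $\F_q[t]$ splits if its degree is even, and is inert otherwise. So there are $\sum_j(-1)^j\tau_j(f)$ choices for the monic part. Finally, $\tau_j(f)=\tau_{2n-j}(f)$.
\end{proof}

\subsection{Small divisors}
Let $D$ be square-free of degree $N$, and put
\[
G(X)=(1-qX^2)\,\mathcal L(X,\chi_{-D})=\sum_ic_iX^i.
\]
By Fact~\ref{F:weil},
\begin{equation}\label{ci}
|c_i|\le\binom{N+1}{i}q^{i/2}.
\end{equation}

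\begin{lemma}\label{lem:small}
For $0\le j\le m$ we have $S_j(D)=q^m\sum_{i\le j}c_iq^{-i}$.
\end{lemma}

\begin{proof}
Let $\rho(u)$ be the number of roots of $z^2\equiv-D\bmod u$. Then $S_j(D)=q^{m-j}\sum_{\deg u=j}\rho(u)$, with $u$ monic. For a prime $P\nmid D$ we have $\rho(P^a)=1+\chi_{-D}(P)$ for all $a\ge1$. For $P\mid D$ we have $\rho(P)=1$, and $\rho(P^a)=0$ for $a\ge2$. Therefore
\[
\sum_u\rho(u)X^{\deg u}=\prod_P\frac{1+X^{\deg P}}{1-\chi_{-D}(P)X^{\deg P}}=\frac{G(X)}{1-qX}.
\]
Now take the coefficient of $X^j$.
\end{proof}

\subsection{Large divisors on average}

\begin{lemma}[Mean square]\label{lem:var}
Let $1\le m\le j\le N/2$. Summing over all $D\in\F_q[t]$ of degree $N$, we have
\[
\sum_D|S_j(D)-S_m(D)|^2\le(N+4^m)\,q^{N+1+m}.
\]
\end{lemma}

\begin{proof}
\emph{Expansion.} For monic $g$ let $\mathfrak c_g$ be the sum of the primitive additive characters of $\F_q[t]/(g)$. Then $1_{u\mid f}=|u|^{-1}\sum_{g\mid u}\mathfrak c_g(f)$. Summing over the monic $u$ of degree $i$ gives
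\begin{equation}\label{ram}
\tau_i(f)=\sum_{\deg g\le i}\frac{\mathfrak c_g(f)}{|g|}.
\end{equation}
This includes $f=0$, with $\tau_i(0)=q^i$. Hence
\[
S_j(D)-S_m(D)=\sum_{m<\deg g\le j}\frac1{|g|}\sum_{z\in V_m}\mathfrak c_g(D+z^2).
\]

\emph{Orthogonality.} Since $2j\le N$, the polynomial $D$ is equidistributed modulo the product of any two of these moduli. So the characters which occur are orthogonal as functions of $D$. By \eqref{ram}, the mean value of $|S_j(D)-S_m(D)|^2$ equals
\[
\sum_{z,z'}\ \sum_{m<\deg g\le j}\frac{\mathfrak c_g(z^2-z'^2)}{|g|^2}=\sum_{z,z'}\ \sum_{i=m+1}^jq^{-i}\,(\tau_i-\tau_{i-1})(z^2-z'^2).
\]

\emph{Estimation.} At most $2q^m$ pairs have $z'=\pm z$, and each contributes at most $N/2$. For any other pair, $z^2-z'^2$ has at most $4^m$ monic divisors, so the contribution is at most $4^mq^{-m}$. The mean value is thus at most $(N+4^m)q^m$.
\end{proof}

\upshot{The bound of Theorem~\ref{thm:div} holds in mean square. It remains to show that no square-free $D$ is exceptional.}

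\section{Varying the discriminant}\label{sec:geom}
Fix $1\le m\le j\le N/2$, and put
\[
\delta=\Big\lfloor\frac{2m}p\Big\rfloor+1,\qquad k_0=m+\delta+1.
\]

\subsection{The family and its compactification}
Let $U\subset\A^{N+1}$ be the open set of square-free polynomials of degree exactly $N$. Let $\pi_j:Z_j\to U$ be the family with fibres
\[
Z_{j,D}=\{(u,v,z):\ uv=D+z^2\}.
\]
Here $u$ is monic of degree $j$, the polynomial $v$ has degree $N-j$ and the same leading coefficient as $D$, and $z\in V_m$. So $Z_{j,D}$ is defined by $N$ equations of degree at most $2$ in $N+m$ variables. The projection to $z$ is finite and surjective, so $\dim Z_{j,D}=m$. Clearly $\#Z_{j,D}(\F_q)=S_j(D)$.

The goal of this section is the following.

\begin{proposition}\label{prop:lisse}
For $i>k_0$, the sheaf $R^i\pi_{j!}\Ql$ is lisse on $U$.
\end{proposition}

We compactify $V_m$ to the projective space $\PP^m$ with coordinates $[w:z]$. Regard $w^2D+z^2$ as a binary form of degree $N$. It is never zero, because $\deg z^2<N$. Its zero scheme
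\[
\mathcal X\subset\PP^1\times\PP^m\times U
\]
is therefore finite and flat of degree $N$ over $\PP^m\times U$.

Let $\overline Z_j$ be the Hilbert scheme of closed subschemes of $\mathcal X$ which are finite and flat of degree $j$ over the base. It is proper with finite fibres over $\PP^m\times U$, and so it is finite over $\PP^m\times U$. Over $w=1$ such a subscheme is the same as a monic divisor of $D+z^2$ of degree $j$. Thus $Z_j$ is the open part $w\ne0$ of $\overline Z_j$.

We shall use that $\overline Z_j$ depends only on the finite scheme $\mathcal X$ over the base, and not on its embedding in $\PP^1$. In the next two subsections we fix a point $D_0\in U(K)$.

\subsection{Singular points in the affine part}

\begin{lemma}\label{lem:int}
The points of $Z_{j,D_0}$ at which $\pi_j$ is not smooth form a set of dimension at most $\delta$.
\end{lemma}

\begin{proof}
\emph{The Jacobian.} The differential of the $N$ equations is
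\[
V_j\times V_{N-j}\times V_m\to V_N,\qquad(\dot u,\dot v,\dot z)\mapsto v\dot u+u\dot v-2z\dot z.
\]
Put $f=D_0+z^2$ and $g=\gcd(u,v)$. The terms $v\dot u+u\dot v$ give all multiples of $g$ in $V_N$. A multiple root of $f$ is not a root of $z$, because $D_0$ is square-free. Since $g^2\mid f$, we get $\gcd(g,z)=1$. So the differential is surjective if $\deg g\le m$.

At a non-smooth point, $f$ therefore has distinct roots $t_1,\dots,t_r$ of multiplicities $e_a\ge2$ with
\[
\sum_{a=1}^r(e_a-1)\ge m.
\]
Choose this set of roots to be minimal. Then the number of $a$ with $p\mid e_a$ is at most $1+(m-1)/(p-1)$, and hence at most $\delta$.

\emph{Tangent spaces.} Fix $e_1,\dots,e_r$; there are finitely many choices. Consider the scheme of tuples $(z,t_1,\dots,t_r)$, with distinct $t_a$, such that $f=(t-t_a)^{e_a}f_a$ and $f_a(t_a)\ne0$ for each $a$. A tangent vector $(\dot z,\dot t_1,\dots,\dot t_r)$ satisfies
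\[
2z\dot z\equiv-e_a\dot t_a\,f_a(t_a)\,(t-t_a)^{e_a-1}\pmod{(t-t_a)^{e_a}}.
\]
As $z(t_a)\ne0$, the polynomial $\dot z\in V_m$ has at least $m$ zeros, counted with multiplicity. So $\dot z=0$, and then $e_a\dot t_a=0$ for all $a$. Hence this scheme has dimension at most $\delta$. The lemma follows because $Z_{j,D_0}$ is finite over $V_m$.
\end{proof}

\subsection{Good and bad points at infinity}\label{sec:good}
A point of $\PP^m$ with $w=0$ is given by some $z\ne0$. The fibre of $\mathcal X$ above it is supported on the set $\mathcal P(z)$ which consists of the roots of $z$ and the point $\infty$. We call a root of $z$ a \emph{branch point} if it is a root of $D_0$, and \emph{ordinary} otherwise.

For $P\in\mathcal P(z)$ we choose a local coordinate $s$, a unit $\beta_P\in K[[s]]$ and further data as follows. The square roots exist because $p$ is odd.
\[
\begin{array}{l|ccccc}
P&s&\beta_P^2&Y_P&a_P&d_P\\\hline
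\text{ordinary}&t-P&D_0&z/\beta_P&0&0\\
\text{branch point}&t-P&D_0/s&z/\beta_P&0&1\\
\infty&1/t&s^ND_0&s^{m-1}z/\beta_P&N-2m+2&0
\end{array}
\]
Up to a unit, the equation $w^2D_0+z^2=0$ near $P$ becomes
\begin{equation}\label{normal}
s^{a_P}Y_P^2+w^2s^{d_P}=0.
\end{equation}
Note that $D_0$ enters only through the power series $Y_P$. Put $\kappa_P=(a_P-d_P)/2$, so that $z^2/D_0=s^{2\kappa_P}Y_P^2$. With $'$ denoting $d/ds$, define
\[
\partial_PY=\begin{cases}Y',&P\text{ ordinary},\\ sY'+\kappa_PY,&\text{otherwise},\end{cases}\qquad\qquad\mu_P=\ord_s\partial_PY_P.
\]
We shall see that $\partial_P$ describes the effect of a small change of coordinate on \eqref{normal}. We call $z$ \emph{good} if
\begin{equation}\label{good}
\sum_{P\in\mathcal P(z)}\mu_P\le m,
\end{equation}
and \emph{bad} otherwise.

\begin{lemma}\label{lem:bad}
The bad points lie in a closed subset of $\{w=0\}\subset\PP^m$ of dimension at most $\delta$.
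\end{lemma}

\begin{proof}
\emph{A differential.} Let $\omega=d\log(z^2/D_0)$. It is non-zero, since $D_0$ has a root which is not a root of $z$, and the residue there is $-1$. Near $P\in\mathcal P(z)$,
\[
\omega=2\,\frac{sY_P'+\kappa_PY_P}{Y_P}\,\frac{ds}s.
\]
Put $e_P=\ord_sY_P$ and $i_P=1+\ord_P\omega\ge0$. Then $\mu_P=e_P+i_P-1$ at ordinary points, and $\mu_P=e_P+i_P$ at the others. Moreover $\sum_Pe_P=m-1$. If $r$ is the number of ordinary points, it follows that
\begin{equation}\label{badcond}
z\text{ is bad}\iff\sum_{P\in\mathcal P(z)}i_P\ge r+2.
\end{equation}

\emph{Wild points.} Call $P$ \emph{wild} if $i_P>0$. This means that the residue $2e_P+2\kappa_P$ vanishes in $K$. So an ordinary point is wild exactly when $p\mid e_P$, and a wild branch point has $e_P\ge(p+1)/2$. Suppose that there are $r_1$ ordinary points which are not wild, $r_2$ wild ordinary points and $r_3$ wild branch points. Then
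\begin{equation}\label{budget}
r_1+pr_2+\tfrac p2\,r_3\le m,
\end{equation}
and there are at most $r_2+r_3+1$ wild points in all. If $z$ is bad, then by \eqref{badcond} we can choose integers $0\le i'_P\le i_P$ at the wild points with $\sum_Pi'_P=r_1+1$.

\emph{Fixing the data.} Fix the multiplicities $e_P$, the set of branch points in $\mathcal P(z)$, and the integers $i'_P$. There are finitely many choices. Fix also the positions of the wild ordinary points, which accounts for $r_2$ parameters. Up to a scalar, $z$ is now determined by its remaining ordinary roots $t_1,\dots,t_{r_1}$. Their multiplicities $e_a$ are prime to $p$, and
\[
\omega=\omega_0+\sum_{a=1}^{r_1}\frac{2e_a\,dt}{t-t_a},
\]
where $\omega_0$ is fixed. We must bound the dimension of the scheme of tuples $(t_a)$ for which $\ord_P\omega\ge i'_P-1$ at every wild point $P$.

\emph{Tangent spaces.} To a tangent vector $(\dot t_a)$ we attach the rational function
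\[
\varphi=\sum_{a=1}^{r_1}\frac{2e_a\dot t_a}{t-t_a}.
\]
It determines the tangent vector, and it is regular at the wild points. The corresponding variation of $\omega$ is $-d\varphi$, so $\ord_Pd\varphi\ge i'_P-1$. Hence the expansion of $\varphi$ modulo $s^{i'_P}$ contains only powers of $s^p$. It therefore lies in a space of dimension $\lceil i'_P/p\rceil$.

These truncated expansions determine $\varphi$. Indeed, a non-zero $\varphi$ has at most $r_1$ poles on $\PP^1$, so it cannot have $r_1+1$ zeros. The tangent space thus has dimension at most
\[
\sum_{P\text{ wild}}\Big\lceil\frac{i'_P}p\Big\rceil\le\frac{r_1+1}p+(r_2+r_3+1)\Big(1-\frac1p\Big)\le\frac{r_1}p+r_2+r_3+1.
\]
Adding the $r_2$ parameters which were fixed and using \eqref{budget}, we obtain a dimension of at most $r_1/p+2r_2+r_3+1\le2m/p+1$.
\end{proof}

\subsection{The family is trivial near good points}
Let $R=K[[\varpi]]$, and let $D\in U(R)$ have reduction $D_0$ modulo $\varpi$. We compare $D$ with the constant polynomial $D_0\in K[t]\subset R[t]$. Fix a non-zero $z_0\in V_m(K)$, and put
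\[
A=R[[b_0,\dots,b_{m-1}]],\qquad z=z_0+\sum_{i<m}b_it^i.
\]
Then $A[[w]]$ is the complete local ring of $\A_R^{m+1}$ at the point $(w,z)=(0,z_0)$ of the special fibre. Let $\mathcal X_D$ and $\mathcal X_{D_0}$ be the zero schemes of $w^2D+z^2$ and $w^2D_0+z^2$ over $A[[w]]$.

\begin{lemma}\label{lem:triv}
If $z_0$ is good, there is an isomorphism $\mathcal X_D\cong\mathcal X_{D_0}$ which covers an automorphism of $A[[w]]$ over $R[[w]]$ and is the identity modulo $\varpi$.
\end{lemma}

\begin{proof}
\emph{Step 1: local equations.} Both schemes are finite over a complete local ring. So they are disjoint unions of local pieces, one for each $P\in\mathcal P(z_0)$. For $D_0$, the piece at $P$ is the spectrum of
\[
A[[w,s]]\big/\big(s^{a_P}(Y_P^0)^2+w^2s^{d_P}\big).
\]
Here $Y^0_P$ is formed from $z$ and $D_0$ as in Subsection~\ref{sec:good}. It lies in $A_0[[s]]$, where $A_0=K[[b_0,\dots,b_{m-1}]]$.

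For $D$ we make the same construction, with one change. At a branch point $P$ we take $s=t-\widetilde P$, where $\widetilde P\in R$ is the root of $D$ which lifts $P$. It exists by Hensel's lemma, since $D_0$ is square-free. We choose the square roots so that they reduce to the $\beta_P$. The piece at $P$ then has an equation of the form \eqref{normal}, with
\[
Y_P\in A[[s]],\qquad Y_P\equiv Y_P^0\bmod\varpi.
\]
It suffices to transform all the $Y_P$ into the $Y_P^0$ at once.

\emph{Step 2: the linear problem.} We claim that the map
\begin{equation}\label{linear}
A_0^m\oplus\bigoplus_PA_0[[s]]\to\bigoplus_PA_0[[s]],\qquad(\gamma,\xi)\mapsto\Big(\sum_i\gamma_i\frac{\partial Y_P^0}{\partial b_i}+\xi_P\,\partial_PY_P^0\Big)_P
\end{equation}
is surjective. By Weierstrass division, $A_0[[s]]/(\partial_PY^0_P)$ is a free $A_0$-module of rank $\mu_P$. By Nakayama's lemma we may therefore set all $b_i=0$. Up to the units $\beta_P$, we are left with the map
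\[
V_m(K)\to\bigoplus_PK[[s]]/(s^{\mu_P})
\]
which takes the Taylor expansions of a binary form of degree $m-1$ at distinct points of $\PP^1$. By \eqref{good} and Hermite interpolation, it is surjective.

\emph{Step 3: one correction.} Suppose that $Y_P\equiv Y_P^0+\varpi^rh_P\bmod\varpi^{r+1}$ for all $P$, with $r\ge1$ and $h_P\in A_0[[s]]$. Choose $(\gamma,\xi)$ with image $(-h_P)_P$ under \eqref{linear}. Let $\theta_P$ be the automorphism of $A[[w,s]]$ over $R[[w]]$ given by
\[
b_i\mapsto b_i+\varpi^r\gamma_i,\qquad s\mapsto\begin{cases}s+\varpi^r\xi_P,&P\text{ ordinary},\\ \lambda_Ps,&\text{otherwise},\end{cases}
\]
where $\lambda_P=1+\varpi^r\xi_P$. Its restriction to $A[[w]]$ is the same for all $P$. In each case
\[
\theta_P\big(s^{a_P}Y_P^2+w^2s^{d_P}\big)=\lambda_P^{d_P}\big(s^{a_P}\widetilde Y_P^{\,2}+w^2s^{d_P}\big),\qquad\widetilde Y_P=\lambda_P^{\kappa_P}\,\theta_P(Y_P).
\]
The power $\lambda_P^{\kappa_P}$ is defined by the binomial series, since $2\kappa_P\in\mathbb Z$ and $p$ is odd. Modulo $\varpi^{r+1}$ we find
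\[
\widetilde Y_P\equiv Y_P+\varpi^r\Big(\sum_i\gamma_i\frac{\partial Y_P^0}{\partial b_i}+\xi_P\,\partial_PY^0_P\Big)\equiv Y_P^0.
\]

\emph{Step 4: the limit.} Apply Step~3 for $r=1,2,\dots$ in turn. The $r$-th automorphism is the identity modulo $\varpi^r$, and the $r$-th unit is $1$ modulo $\varpi^r$. So the composites converge $\varpi$-adically. The limit maps the ideal of each piece of $\mathcal X_D$ onto that of the corresponding piece of $\mathcal X_{D_0}$, and its restriction to $A[[w]]$ does not depend on $P$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lisse}}
We apply Fact~\ref{F:vc}(d). Let $D\in U(R)$ have reduction $D_0$, and let $T$ be the pullback of $\overline Z_j$ along $D$. It is proper over $R$, with fibres of dimension at most $m$. Let $\mathcal F$ be the constant sheaf on $\{w\ne0\}$, extended by zero to $T$, and put $\Phi=\Phi(\mathcal F)$. By proper base change, the specialisation map of $R^i\pi_{j!}\Ql$ is the map $H^i(T_0,\mathcal F)\to H^i(T_1,\mathcal F)$.

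\emph{The affine part.} By Fact~\ref{F:vc}(b) and Lemma~\ref{lem:int}, the support of $\Phi$ in $\{w\ne0\}$ has dimension at most $\delta$.

\emph{The part at infinity.} Let $\widehat T$ be the pullback of $T$ along the smooth map $\A^{m+1}\setminus\{0\}\to\PP^m$. Let $\widehat T'$ be formed in the same way from the constant polynomial $D_0$. We regard both as schemes over $\A^1_R$ by means of $w$.

Let $z_0$ be good. The isomorphism of Lemma~\ref{lem:triv} induces one between the Hilbert schemes of $\mathcal X_D$ and $\mathcal X_{D_0}$. So the complete local rings of $\widehat T$ and $\widehat T'$ at the points above $(0,z_0)$ are isomorphic over $\A^1_R$. By Fact~\ref{F:artin}, these points have common \'etale neighbourhoods over $\A^1_R$. The two sheaves agree there, because both are pulled back from $\A^1_R$.

Now $\widehat T'$ and its sheaf come from $K$ by base change. Hence $\Phi$ vanishes above $[0:z_0]$, by Fact~\ref{F:vc}(b). By Lemma~\ref{lem:bad}, the support of $\Phi$ in $\{w=0\}$ also has dimension at most $\delta$.

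\emph{Conclusion.} By Fact~\ref{F:vc}(c), the sheaf $\mathcal H^a\Phi$ is supported in dimension at most $\min(\delta,m-a)$. If $H^b(T_0,\mathcal H^a\Phi)\ne0$, it follows that
\[
b\le2\min(\delta,m-a)\le\delta+m-a.
\]
Thus $H^i(T_0,\Phi)=0$ for $i>m+\delta$. By Fact~\ref{F:vc}(a), the specialisation map is bijective for $i>m+\delta+1=k_0$.\qed

\upshot{Every Frobenius eigenvalue in $S_j(D)$ of size greater than $q^{k_0/2}$ comes from a sheaf which is lisse on all of $U$.}

\section{Proofs of the main results}\label{sec:proofs}
\recall{We have $\#Z_{j,D}(\F_q)=S_j(D)$ and $k_0/2\le(\frac12+\frac1p)m+1$. Lemma~\ref{lem:var} holds over every finite field of odd order, and in particular over each $\F_{q^r}$.}

\subsection{Proof of Theorem~\ref{thm:div}}
For $D\in U(\F_{q^r})$ put
\[
E_r(D)=\#Z_{j,D}(\F_{q^r})-\#Z_{m,D}(\F_{q^r}).
\]
In Steps~1 and~2 the implied constants may depend on $q$ and $N$, but not on $r$ or $D$.

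\emph{Step 1: the lisse part.} By Proposition~\ref{prop:lisse} and Fact~\ref{F:deligne}(b), we can write
\[
\sum_{i>k_0}(-1)^i\big([R^i\pi_{j!}\Ql]-[R^i\pi_{m!}\Ql]\big)=\sum_\nu n_\nu[\mathcal S_\nu]
\]
in the Grothendieck group of lisse sheaves on $U$. Here the $\mathcal S_\nu$ are irreducible, pure and pairwise non-isomorphic, and the $n_\nu$ are non-zero integers. By Fact~\ref{F:deligne}(a),(b),
\begin{equation}\label{split}
E_r(D)=\sum_\nu n_\nu\tr(\Frob_D\mid\mathcal S_\nu)+O(q^{rk_0/2}).
\end{equation}

\emph{Step 2: all weights are at most $k_0$.} Suppose that the largest weight $k$ of an $\mathcal S_\nu$ exceeds $k_0$. Let $I$ be the set of $\nu$ for which $\mathcal S_\nu$ has weight $k$, and put
\[
M_r=q^{-r(N+1)}\sum_{D\in U(\F_{q^r})}\Big|q^{-rk/2}\sum_{\nu\in I}n_\nu\tr(\Frob_D\mid\mathcal S_\nu)\Big|^2.
\]
By Lemma~\ref{lem:var}, the mean square of $E_r$ is $O(q^{rm})$. Since $k>k_0>m$, it follows from \eqref{split} that $M_r\to0$.

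On the other hand, by purity, the complex conjugate of $\tr(\Frob_D\mid\mathcal S_\nu)$ is $q^{rk}\tr(\Frob_D\mid\mathcal S_\nu^\vee)$ for $\nu\in I$. So Fact~\ref{F:deligne}(c) gives
\[
M_r=\sum_{\nu,\nu'\in I}n_\nu n_{\nu'}\tr\big(\Frob_q^r\mid(\mathcal S_\nu\otimes\mathcal S_{\nu'}^\vee)_0\big)+O(q^{-r/2}).
\]
In characteristic zero, a tensor product of irreducible representations is semisimple. Hence the eigenvalue $1$ occurs on $(\mathcal S_\nu\otimes\mathcal S_{\nu'}^\vee)_0$ with multiplicity $\dim\operatorname{Hom}(\mathcal S_{\nu'},\mathcal S_\nu)$. This is $1$ if $\nu=\nu'$ and $0$ otherwise. All other eigenvalues lie on the unit circle, so their powers have average zero. Therefore
\[
\frac{M_1+\dots+M_r}r\longrightarrow\sum_{\nu\in I}n_\nu^2>0,
\]
a contradiction. We conclude from \eqref{split} that
\begin{equation}\label{everyD}
E_r(D)=O(q^{rk_0/2})\qquad\text{for every }D\in U(\F_{q^r}).
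\end{equation}

\emph{Step 3: the constant.} Fix $D\in U(\F_q)$. By Fact~\ref{F:deligne}(a), there are distinct non-zero complex numbers $\alpha$ and non-zero integers $l_\alpha$ with $E_r(D)=\sum_\alpha l_\alpha\alpha^r$ for all $r\ge1$. Fact~\ref{F:betti}, applied to $Z_{j,D}$ and to $Z_{m,D}$, gives
\[
\sum_\alpha|l_\alpha|\le2\binom{N+m-1}{N-1}3^{N+m}\le6^{N+m}.
\]
The series $\sum_rE_r(D)X^r$ has a pole at each $1/\alpha$. By \eqref{everyD} it converges for $|X|<q^{-k_0/2}$. So $|\alpha|\le q^{k_0/2}$ for all $\alpha$, and
\[
|S_j(D)-S_m(D)|=|E_1(D)|\le6^{N+m}q^{k_0/2}.
\]
This proves Theorem~\ref{thm:div}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Put $B=6^{N+m}q^{(\frac12+\frac1p)m+1}$. By Lemma~\ref{lem:small} and Theorem~\ref{thm:div},
\[
\Big|S_j(D)-q^m\sum_{i\le\min(j,m)}c_iq^{-i}\Big|\le B\qquad(0\le j\le n),
\]
and the left-hand side is zero for $j\le m$. We insert this into Lemma~\ref{lem:red}. For $\sigma=-1$ we use the identity $2\sum_{j=i}^{n-1}(-1)^j+(-1)^n=(-1)^i$. In both cases we obtain
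\[
\Big|\frac{\Rr(D;m)}{q-\sigma}-q^m\sum_{i\le m}c_i\Big(\frac\sigma q\Big)^i\Big|\le NB.
\]
By \eqref{ci}, extending the sum to all $i$ costs at most $2^{N+1}q^{(m-1)/2}\le NB$. Since $\big(\frac\eta u\big)=\sigma^{\deg u}$, the complete sum is
\[
G(\sigma/q)=\Big(1-\frac1q\Big)L(1,\chi_{-\eta D}).
\]
This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:linnik}}
\emph{(i)} By Fact~\ref{F:weil}, $(1-1/q)L(1,\chi_{-\eta D})\ge(1-q^{-1/2})^N$. We have $q\ge3$, $2N\le2^N$ and $m\le N/2$, and also $2\cdot6^{3/2}/(1-3^{-1/2})<70$. So the relative error in Theorem~\ref{thm:main} is at most
\[
70^Nq^{1-(\frac12-\frac1p)m}\le70^Nq^{1-m/6}.
\]
If $q\ge70^{12/\varepsilon}$ and $m\ge\varepsilon N$, then $70^N\le q^{m/12}$, and (i) follows.

\emph{(ii)} Take $\eta=-1$ and $m=\lceil\varepsilon N\rceil$. Then $12<m\le N/2$, so $\Rr(D;m)>0$ by (i). This solves the first equation with $\deg x_3\le m-1<\varepsilon N$.

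For the second equation, apply this to $-D$. We obtain $D-x_3^2=-(x_1^2+x_2^2)$. Choose $a,b\in\F_q$ with $a^2+b^2=-1$. Then
\[
D=(ax_1-bx_2)^2+(bx_1+ax_2)^2+x_3^2,
\]
and the degrees are as required.\qed

\section{Open problems}\label{sec:open}
\begin{enumerate}[leftmargin=*]
\item \emph{One field for all $\varepsilon$.} The condition $q\ge q_0(\varepsilon)$ comes from the exponential number of Frobenius eigenvalues. Removing it seems to require cancellation between them.
\item \emph{Repeated factors.} We have not treated the analogues of the non-fundamental and square discriminants of \cite{Ba}. There $D$ should move among the polynomials with the same pattern of multiple roots, and Lemma~\ref{lem:var} does not apply to so thin a family.
\item \emph{Caps.} The covering conjecture of Bourgain, Rudnick and Sarnak \cite{BRS} concerns small caps around arbitrary points. Its function field form would need a version of Lemmas~\ref{lem:bad} and~\ref{lem:triv} which is uniform in the centre.
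\item \emph{The integers.} Mean square estimates in the spirit of Lemma~\ref{lem:var} are known over $\mathbb Z$ \cite{Wo,SZ}. We know of no substitute for Proposition~\ref{prop:lisse}, and Linnik's original conjecture remains open.
\end{enumerate}

\end{document}
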